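\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notation}{Notation}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\W}{\mathbb W}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cL}{\mathcal L}
\newcommand{\dbar}{\bar\partial}
\newcommand{\ddb}{i\partial\bar\partial}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
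\newcommand{\proofstep}[1]{\smallskip\noindent\emph{#1}}

\title[Uniqueness of shrinkers as maximizers of entropy]{Uniqueness of shrinking K\"ahler--Ricci solitons as maximizers of entropy among complete K\"ahler metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete shrinking gradient K\"ahler--Ricci soliton is, up to biholomorphism, the only maximizer of Perelman's entropy among complete K\"ahler metrics in the first Chern class which have finite weighted volume or bounded curvature. On $\C^n$ all complete K\"ahler metrics are allowed. Thus in the uniqueness theorem for shrinkers, the soliton equation for the second metric can be replaced by a single numerical inequality. The second metric may even be defined on another manifold, which only has to contain a neighborhood of the exceptional fiber of the shrinker. In particular a shrinker is determined by the complex analytic germ along this fiber.
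\end{abstract}

\maketitle

\section{Introduction}

By a \textbf{shrinker} $(M,\omega_0,X)$ we mean a complete K\"ahler manifold of complex dimension $n$, together with a real holomorphic gradient vector field $X=\nabla f_0$, such that
\[
  \Ric(\omega_0)+\ddb f_0=\omega_0 .
\]
All manifolds are connected. Esparza \cite[Thm.~1.1]{Esp} proved that two shrinkers on one complex manifold differ by a biholomorphism if their Ricci curvatures decay at infinity. The decay assumption has since been removed by Esparza--Zhang \cite{EZ}. Here we remove the assumption that the second metric is a soliton, and the assumption that it lives on the same manifold.

For a K\"ahler metric $\omega$ put $dV=\omega^n/((2\pi)^nn!)$, $S=\tr_\omega\Ric(\omega)$ and $|\partial u|^2=\frac12|\nabla u|^2$. Perelman's \textbf{entropy} \cite{Per} at scale $1/2$ is
\begin{equation}\label{eq:mu}
  \mu(\omega)=\inf\left\{\int\big(4|\partial u|^2+Su^2-u^2\log u^2\big)\,dV-2n \ \middle|\ u\in C_c^\infty,\ \int u^2\,dV=1\right\}.
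\end{equation}
It takes values in $[-\infty,\infty)$. The main theorem is the following.

\begin{thm}\label{thm:main}
Let $(M,\omega_0,X)$ be a shrinker. Let $\omega$ be a complete K\"ahler metric on $M$ with $\Ric(\omega)+\ddb F=\omega$ for some smooth real function $F$. Assume one of the following:
\begin{enumerate}
\item[(a)] $\int_Me^{-F}\omega^n<\infty$;
\item[(b)] $\omega$ has bounded curvature;
\item[(c)] $(M,\omega_0)$ is flat $\C^n$.
\end{enumerate}
Then $\mu(\omega)\le\mu(\omega_0)$. Equality holds if and only if $\psi^*\omega=\omega_0$ for some biholomorphism $\psi$ of $M$.
\end{thm}

Since $H^1(M,\mathcal O)=0$, the existence of $F$ only says that $\omega\in2\pi c_1(M)$. We do not ask that $\nabla F$ be holomorphic, that $\omega$ have any symmetry, or that it be comparable to $\omega_0$ at infinity. In cases (a) and (c) there is no condition on the curvature. Every shrinker satisfies (a), so applying the theorem to two shrinkers in both orders returns the uniqueness statements of \cite{Esp,EZ}.

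By Sun--Zhang \cite{SZ}, a shrinker has a canonical proper map $\pi\colon M\to Y$ to an affine cone. The fiber $E$ over the vertex is the \textbf{exceptional fiber}. Theorem~\ref{thm:main} is deduced from a statement that only involves a neighborhood of $E$.

\begin{thm}\label{thm:local}
Let $(M,\omega_0,X)$ be a shrinker, and let $N$ be a complex manifold containing a neighborhood of $E\subset M$ as an open subset. Let $\omega$ be a complete K\"ahler metric on $N$ which is the curvature of a hermitian holomorphic line bundle $L$. Suppose that $K_N+L$ has a square-integrable holomorphic section $h_0$ with no zeros on $E$. Then $\mu(\omega)\le\mu(\omega_0)$. Equality holds if and only if $\psi^*\omega=\omega_0$ for some biholomorphism $\psi\colon M\to N$.
\end{thm}

The manifold $N$ may be compact, and it is not assumed to be algebraic or pseudoconvex. Neither the completeness of $\omega$ nor the existence of $h_0$ can be dropped, see Remark~\ref{rmk:sharp}.

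\begin{cor}\label{cor:germ}
Let $(M_i,\omega_i,X_i)$, $i=1,2$, be shrinkers with exceptional fibers $E_i$. If a neighborhood of $E_1$ is biholomorphic to an open subset of $M_2$, then either $\mu(\omega_2)<\mu(\omega_1)$, or there is a biholomorphism $\psi\colon M_1\to M_2$ with $\psi^*\omega_2=\omega_1$ and $\psi_*X_1=X_2$. The second alternative holds whenever $E_1$ and $E_2$ have biholomorphic neighborhoods.
\end{cor}

We expect Theorem~\ref{thm:main} to hold for every complete K\"ahler metric in $2\pi c_1(M)$, as it does on $\C^n$. We have not proved this for general $M$.

\subsection{Motivation}
The entropy is monotone along Ricci flow and shrinkers are its critical points. The uniqueness theorem says that $2\pi c_1(M)$ contains at most one of these up to biholomorphism. It says nothing about the other metrics in the class, through which a flow passes. Theorem~\ref{thm:main} identifies the critical point as a global maximum, strict modulo biholomorphisms. The local version reflects the fact that a singularity of the K\"ahler--Ricci flow forms near a contracted fiber, so that its model should not depend on the rest of the manifold.

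\subsection{Related work}
For compact manifolds uniqueness is due to Tian--Zhu \cite{TZ00,TZ02}. After \cite{Esp}, the curvature hypothesis was removed on resolutions of cones by Conlon--Deruelle \cite{CDa} and Li--Zhang \cite{LZ}. The general result is the following. Its statement about vector fields was also obtained in \cite{CDb}.

\begin{thm}[{\cite[Thm.~1.2]{EZ}}; \cite{TZ00,TZ02} in the compact case]\label{thm:EZ}
If $(\omega_0,X_0)$ and $(\omega_1,X_1)$ are shrinkers on the same complex manifold, then some biholomorphism $\psi$ satisfies $\psi^*\omega_1=\omega_0$ and $\psi_*X_0=X_1$.
\end{thm}

We do not reprove Theorem~\ref{thm:EZ}. It is used once, in the last step of the proof of Theorem~\ref{thm:local}.

On a compact Fano manifold, the fact that a soliton maximizes the entropy was shown by Tian--Zhang--Zhang--Zhu \cite{TZZZ} for invariant metrics. For arbitrary metrics see He \cite{He} and Dervan--Sz\'ekelyhidi \cite{DS}, and for other polarizations see Inoue \cite{Ino}. From these works we take the idea of testing the entropy with the Ricci potential and comparing the result with the slope of a ray of metrics. An algebraic counterpart of the rigidity in Corollary~\ref{cor:germ} is the uniqueness of the valuation minimizing the weighted volume of a Fano fibration germ, proved by Han--Miao--Qi--Wang--Zhang \cite{HMQWZ}. We do not use their result.

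\subsection{Methods and Outline}
The arguments of \cite{Esp,EZ} rest on the convexity of $-\log\int e^{-\phi}$ along geodesics. This holds for torus-invariant metrics because invariant holomorphic functions are constant. Without the symmetry it fails, even on $\C$. We therefore replace the measure $e^{-F}dV$ by the Bergman kernel of $K_N+L$ at $E$.

Section~\ref{sec:weights} collects facts about the weights of $X$ on pluri-anticanonical sections. In Section~\ref{sec:ineq} we use envelopes with prescribed singularities, in the style of Ross--Witt Nystr\"om \cite{RWN}, to build a function $\tau$ on $N$ which stands in for the soliton potential. Its sublevel sets have at most the volume of those of $f_0$. Its mean with respect to the Bergman kernel is nonpositive, by an argument modeled on Berndtsson--Lempert \cite{BL}. These two facts give the inequality. They also give enough decay to use the Bergman kernel as a test function without any control of the curvature.

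Section~\ref{sec:equality} treats equality. The Bergman kernel then minimizes \eqref{eq:mu}, and this forces $\omega$ to be a shrinker with some vector field $X'$. We compare the weights of $X$ and $X'$, and obtain a biholomorphism $M\to N$ by flowing backward along $X$ and forward along $X'$. A limit of this form appears in \cite[\S5]{Esp} for vector fields that agree to high order along $E$. Here the convergence comes from the equality of entropies. In Section~\ref{sec:appl} we construct $h_0$ in the three cases of Theorem~\ref{thm:main}. The appendix contains the version of Berndtsson's convexity theorem that we need.

\section{Weight spaces of a shrinker}\label{sec:weights}

\subsection{Setup and Definitions}

\begin{notation}
We write $\Delta=\tr_\omega\ddb$, and volumes are measured with $dV$. Hermitian metrics are written additively, so that the metric $\phi$ on $L$ has curvature $\omega=\ddb\phi$. A section $s$ of $K_N+(k+1)L$ defines a measure $|s|^2e^{-(k+1)\phi}$, whose density with respect to $dV$ we call $|s|_\phi^2$. We let $\cH_k=\cH_k(\phi)$ be the Hilbert space of holomorphic sections with $\|s\|^2=\int|s|^2_\phi\,dV<\infty$. Its Bergman function is $b_k=\sup_{\|s\|\le1}|s|_\phi^2$.

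On a complete manifold, $\chi_j$ denotes a sequence in $C_c^\infty$ with values in $[0,1]$, eventually equal to $1$ on each compact set, and with $\sup|\partial\chi_j|\to0$.
\end{notation}

We use two standard results on complete K\"ahler manifolds. Neither requires a curvature bound, because the bundles are twisted by the canonical bundle.

\begin{thm}\label{thm:L2}
Let $(N,\omega)$ be a complete K\"ahler manifold of dimension $n$, and $L$ a holomorphic line bundle.
\begin{enumerate}
\item[(i)] \textup{\cite[Thm.~5.1]{Dem}} Let $\Psi$ be a possibly singular metric on $L$ with $\ddb\Psi\ge c\,\omega$, $c>0$. Every $\dbar$-closed $L$-valued $(n,1)$-form $\alpha$ with $\|\alpha\|_\Psi<\infty$ equals $\dbar U$ for some $U$ with $\|U\|_\Psi^2\le c^{-1}\|\alpha\|^2_\Psi$.
\item[(ii)] \textup{\cite[Thm.~6.1.1]{MM}} If $\omega=\ddb\phi$ for a metric $\phi$ on $L$, then $k^{-n}b_k\to1$ locally uniformly.
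\end{enumerate}
\end{thm}

Let $(M,\omega_0,X)$ be a shrinker. We always normalize the potential so that
\begin{equation}\label{eq:norm}
  \Delta f_0-|\partial f_0|^2+f_0=0,\qquad\text{equivalently}\qquad S+|\partial f_0|^2=f_0+n .
\end{equation}
Then $|\partial f_0|^2\le f_0+n$ because $S\ge0$ \cite{Chen}, and $X$ is complete \cite{Zha}. Put
\[
  \lambda_0=\min f_0,\qquad V(\lambda)=\vol\{f_0\le\lambda\},\qquad \W=\int_Me^{-f_0}dV_0=\int_\R e^{-\lambda}V(\lambda)\,d\lambda .
\]
By Cao--Zhou \cite{CZ}, $f_0$ is proper and $V(\lambda)=O(\lambda^n)$ as $\lambda\to\infty$. By Carrillo--Ni \cite{CN}, the infimum in \eqref{eq:mu} is the value of the functional at $u^2=e^{-f_0}/\W$, which gives
\begin{equation}\label{eq:CN}
  \mu(\omega_0)=\log\W-n .
\end{equation}

Let $\gamma_t$ be the flow of $X/2$. Define a metric $\phi_0$ on $-K_M$, with curvature $\omega_0$, by $e^{-\phi_0}=e^{-f_0}dV_0$. Equation \eqref{eq:norm} says that
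\begin{equation}\label{eq:flow}
  \frac d{dt}\gamma_t^*\phi_0=f_0\circ\gamma_t .
\end{equation}
The closure of the flow of $JX$ is a compact torus $T$ of holomorphic isometries.

\begin{thm}[{\cite[Thm.~3.1]{SZ}}]\label{thm:SZ}
$M$ is quasi-projective and $T$ acts algebraically. The ring of regular functions is generated by finitely many $y_j$ with $Xy_j=a_jy_j$ and $a_j>0$. The map $\pi=(y_1,\dots,y_l)\colon M\to Y\subset\C^l$ is projective with connected fibers, and $-K_M$ is $\pi$-ample.
\end{thm}

Thus $E=\pi^{-1}(0)$ is compact and connected. If $M$ is compact then $l=0$ and $E=M$. The sets $B=\{|\pi|<\delta\}$ form a basis of neighborhoods of $E$. They are precompact and $T$-invariant, and they satisfy $\gamma_{-t}(B)\subset B$ for $t\ge0$ and $\bigcup_t\gamma_t(B)=M$.

\subsection{Counting weight vectors}
For $k\ge0$ and $w\in\R$ let $R_{k,w}$ be the space of holomorphic sections $s$ of $-kK_M$ with $\gamma_t^*s=e^{wt/2}s$. The nonzero ones are exactly the weight spaces of $T$. We put
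\[
  R_k=\bigoplus_wR_{k,w},\qquad R_{k,\le a}=\bigoplus_{w\le a}R_{k,w}.
\]

\begin{lem}\label{lem:weights}\leavevmode
\begin{enumerate}
\item[(i)] $R_k$ is the space of algebraic sections of $-kK_M$, and each $R_{k,\le a}$ is finite-dimensional.
\item[(ii)] $\cH_k(\phi_0)$ is the Hilbert direct sum of the $R_{k,w}$, and
\[
  (k+1)\int_M f_0\,|s|^2e^{-(k+1)\phi_0}=w\,\|s\|^2\qquad\text{for }s\in R_{k,w}.
\]
\item[(iii)] $\limsup_{k\to\infty}k^{-n}\dim R_{k,\le k\lambda}\le V(\lambda)$ for every $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The algebraic sections form a module over $\C[y]$ generated by finitely many weight vectors $s_i$. By relative GAGA and Cartan's Theorem~B, each holomorphic section is $\sum g_i(y)s_i$ with $g_i$ entire on $\C^l$. If the section is a weight vector, averaging over $T$ makes the $g_i$ weighted homogeneous. They are then polynomials, as $a_j>0$. Both claims follow.

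(ii) Let $s\in R_{k,w}$, $\nu=|s|^2e^{-(k+1)\phi_0}$ and $c=w/(k+1)$. By \eqref{eq:flow} we have $\frac12\cL_X\nu=-(k+1)(f_0-c)\nu$. So for every smooth $\theta\colon\R\to\R$ vanishing near $+\infty$,
\begin{equation}\label{eq:stokes}
  (k+1)\int\theta(f_0)(f_0-c)\,d\nu=\int\theta'(f_0)\,|\partial f_0|^2\,d\nu .
\end{equation}
Take $\theta_j(x)=\theta_1(x/j)$, where $\theta_1$ is nonincreasing, equal to $1$ for $x\le1$ and to $0$ for $x\ge2$. The right side is nonpositive, which shows $\int(1+|f_0|)\,d\nu<\infty$. The right side is also $O(\nu\{f_0\ge j\})$, so it tends to zero. This proves the formula. The decomposition is that of a unitary representation of $T$.

(iii) Suppose $\|s\|=1$. Using $(x-c)\theta_j(x)$ in \eqref{eq:stokes} and letting $j\to\infty$ gives
\[
  (k+1)\int(f_0-c)^2\,d\nu\le\int|\partial f_0|^2\,d\nu\le c+n .
\]
Fix $\eps>0$. By Chebyshev's inequality, $\nu\{f_0\le\lambda+\eps\}\ge1-O(1/k)$ uniformly for $w\le k\lambda$. Summing over an orthonormal basis of weight vectors, we get
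\[
  (1-O(1/k))\dim R_{k,\le k\lambda}\le\int_{\{f_0\le\lambda+\eps\}}b_k\,dV_0 .
\]
Now apply Theorem~\ref{thm:L2}(ii) and let $\eps\to0$.
\end{proof}

\section{The entropy inequality}\label{sec:ineq}

We work in the setting of Theorem~\ref{thm:local}. Choose $B$ so small that a neighborhood of $\bar B$ lies in $N$ and contains no zero of $h_0$. On this neighborhood $h_0$ identifies $L$ with $-K_M$, and hence $K_N+(k+1)L$ with $-kK_M$. Until \S\ref{sub:test} we use only this local identification, and no global property of $h_0$.

Put $C_0=\max_{\bar B}(\phi-\phi_0)$ and $\|s\|_B^2=\int_B|s|^2e^{-(k+1)\phi_0}$. The restriction of $s\in\cH_k$ to $B$ has a Fourier expansion $s=\sum_ws_w$ under $T$. Each $s_w$ extends by homogeneity to an element of $R_{k,w}$. We have
\begin{equation}\label{eq:fourier}
  \|s\|_B^2\le e^{(k+1)C_0}\|s\|^2,\qquad
  \|\gamma_{-t}^*s\|_B^2=\sum_we^{-wt}\|s_w\|_B^2\quad(t\ge0).
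\end{equation}
Let $P_{k,\lambda}\colon\cH_k\to R_{k,\le k\lambda}$ be the bounded operator $s\mapsto\sum_{w\le k\lambda}s_w$.

\subsection{A substitute for the soliton potential}

\begin{defn}\label{def:tau}
For $\lambda\ge\lambda_0$ let $\cP_\lambda$ be the set of $\omega$-plurisubharmonic functions $\rho\le0$ on $N$ such that
\begin{equation}\label{eq:Pl}
  \gamma_{-t}^*(\phi+\rho)\le\phi_0+C_0-\lambda t\qquad\text{on $B$, for all }t\ge0 .
\end{equation}
We allow $\rho\equiv-\infty$. Set
\[
  \rho_\lambda=\sup\cP_\lambda,\qquad \tau(x)=\sup\{\lambda\mid\rho_\lambda(x)=0\}\in[\lambda_0,\infty].
\]
\end{defn}

The constraints are upper bounds by continuous functions, so they survive upper semicontinuous regularization. Hence $\rho_\lambda\in\cP_\lambda$. The family $\rho_\lambda$ is nonincreasing in $\lambda$, so $\tau$ is measurable. By \eqref{eq:flow} we have $\rho_{\lambda_0}=0$.

\begin{lem}\label{lem:vol}
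For every $\lambda\ge\lambda_0$,
\[
  \vol\{\tau<\lambda\}\le\vol\{\rho_\lambda<0\}\le\liminf_{k\to\infty}k^{-n}\rank P_{k,\lambda}\le V(\lambda).
\]
In particular $\int_Ne^{-\tau}dV\le\W$.
\end{lem}

\begin{proof}
The first inequality is clear and the third is Lemma~\ref{lem:weights}(iii). For the second, let $b_{k,\lambda}\le b_k$ be the Bergman function of the closed subspace $\ker P_{k,\lambda}$. Consider the upper semicontinuous regularization
\[
  \rho=\Big(\limsup_{k\to\infty}\frac1{k+1}\log b_{k,\lambda}\Big)^* .
\]
Since $b_k=O(k^n)$ locally uniformly, $\rho$ is nonpositive and $\omega$-plurisubharmonic, possibly $\equiv-\infty$. If $s\in\ker P_{k,\lambda}$ and $\|s\|\le1$, then $\|\gamma_{-t}^*s\|_B^2\le e^{(k+1)C_0-k\lambda t}$ by \eqref{eq:fourier}. For fixed $t\ge 0$ the sub-mean value inequality therefore gives, locally uniformly on $B$,
\[
  (b_{k,\lambda}\circ\gamma_{-t})\,e^{(k+1)(\gamma_{-t}^*\phi-\phi_0)}\le e^{(k+1)C_0-k\lambda t+o(k)} .
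\]
So $\rho\in\cP_\lambda$ and $\rho\le\rho_\lambda$. Thus $b_{k,\lambda}\to0$ at each point of $\{\rho_\lambda<0\}$, and $k^{-n}(b_k-b_{k,\lambda})\to1$ there. As $\int_N(b_k-b_{k,\lambda})\,dV=\rank P_{k,\lambda}$, Fatou's lemma concludes the proof.
\end{proof}

\subsection{The moment estimate}

\begin{prop}\label{prop:moment}
Fix $k\ge0$ and $w\in\R$. Let $\ell\ne0$ be a linear functional on $\cH_k$ such that $\ell(s)$ depends only on $s_w$. Let $h\in\cH_k$ be a unit vector orthogonal to $\ker\ell$. Then
\[
  (k+1)\int_N\tau\,|h|_\phi^2\,dV\le w .
\]
\end{prop}

\begin{proof}
Let $\Lambda\subset[\lambda_0,\infty)$ be a finite set containing $\lambda_0$, and put
\[
  v_t=\max_{\lambda\in\Lambda}(\rho_\lambda+\lambda t),\qquad
  \|s\|_t^2=\int_N|s|^2e^{-(k+1)(\phi+v_t)} .
\]
Then $v_0=0$, the function $v_t$ is uniformly Lipschitz in $t$, and $\phi+v_{\operatorname{Re}\zeta}$ is plurisubharmonic on $N\times\C$. Write $\|\ell\|_t$ for the dual norm. By Proposition~\ref{prop:convex}, $\log\|\ell\|_t^2$ is convex in $t$.

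For $t\ge0$ we have $\gamma_{-t}^*(\phi+v_t)\le\phi_0+C_0$ on $B$ by \eqref{eq:Pl}. Restricting the integral to $\gamma_{-t}(B)$ and using \eqref{eq:fourier}, we find
\[
  \|s\|_t^2\ge e^{-(k+1)C_0}\|\gamma_{-t}^*s\|_B^2\ge e^{-(k+1)C_0}e^{-wt}\|s_w\|_B^2\ge c\,e^{-wt}|\ell(s)|^2 ,
\]
with $c>0$ independent of $s$ and $t$. So the convex function $\log\|\ell\|_t^2-wt$ is bounded above on $[0,\infty)$, and hence nonincreasing. Since $|\ell(h)|=\|\ell\|_0$, this gives $\|h\|_t^2\ge e^{-wt}$ for $t\geq0$.

Let $\tau_\Lambda(x)=\max\{\lambda\in\Lambda\mid\rho_\lambda(x)=0\}$. Then $v_t\ge t\tau_\Lambda$, so
\[
  \int_Ne^{-(k+1)t\tau_\Lambda}|h|^2_\phi\,dV\ge e^{-wt}\qquad(t\ge0),
\]
with equality at $t=0$. Differentiating there proves the claim for the bounded function $\tau_\Lambda$. As $\Lambda$ increases to a countable dense set, $\tau_\Lambda$ increases to $\tau$.
\end{proof}

\subsection{The Bergman kernel as a test function}\label{sub:test}

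Suppose $u\ge0$ satisfies $\int u^2dV=1$ and $\int\tau u^2dV<\infty$. Put $\tilde\tau=\tau-\lambda_0+1$. For $\frac n{n+1}<a<1$, H\"older's inequality gives
\begin{equation}\label{eq:holder}
  \int u^{2a}\,dV\le\Big(\int\tilde\tau\,u^2\,dV\Big)^a\Big(\int\tilde\tau^{-a/(1-a)}\,dV\Big)^{1-a}<\infty .
\end{equation}
The last integral is finite by Lemma~\ref{lem:vol}, since $V(\lambda)=O(\lambda^n)$. In the next lemma this extra integrability takes the place of a curvature bound. We do not claim that $|\partial u|^2$ or $Su^2$ is integrable.

\begin{lem}\label{lem:test}
Let $(N,\omega)$ be complete and $\kappa\in\R$. Let $u$ be the pointwise norm of a holomorphic section of a smooth hermitian line bundle, with $\Delta\log u^2=S-\kappa$ on $\{u>0\}$. Assume $\int u^2dV=1$ and $\int u^{2a_0}dV<\infty$ for some $a_0\in(0,1)$. Let $Q(\cdot,\cdot)$ be the symmetric bilinear form of
\[
  Q(\xi)=\int\big(4|\partial\xi|^2+(S-\kappa)\xi^2\big)\,dV .
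\]
If $\mu(\omega)>-\infty$, then for every real $\xi\in C_c^\infty(\{u>0\})$, with $I=\int(u+\xi)^2dV$,
\begin{equation}\label{eq:test}
  (\mu(\omega)+2n-\kappa)\,I\le2Q(u,\xi)+Q(\xi)-\int(u+\xi)^2\log(u+\xi)^2\,dV+I\log I .
\end{equation}
In particular $\mu(\omega)+2n-\kappa\le-\int u^2\log u^2\,dV$.
\end{lem}

\begin{proof}
Fix $a\in(a_0,1)$ and put $u_a=u^a$. Locally $u_a$ is $|g|^a$ times a smooth positive function, with $g$ holomorphic. Bounded plurisubharmonic functions lie in $W^{1,2}_{\rm loc}$, and their Laplacians do not charge hypersurfaces. So $u_a\in W^{1,2}_{\rm loc}$, and
\[
  \Delta u_a^2=4|\partial u_a|^2+a(S-\kappa)u_a^2
\]
holds on all of $N$ in the sense of distributions. We use this to eliminate $S-\kappa$ and integrate by parts:
\[
  Q(\chi_ju_a)=\int\Big(4u_a^2|\partial\chi_j|^2+\big(8-\tfrac4a\big)\chi_ju_a\operatorname{Re}\langle\partial\chi_j,\partial u_a\rangle-4\big(\tfrac1a-1\big)\chi_j^2|\partial u_a|^2\Big)dV .
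\]
Because $a<1$, the last term absorbs the cross term. Hence
\[
  Q(\chi_ju_a)\le C_a\int u_a^2|\partial\chi_j|^2\,dV\longrightarrow0 .
\]

By scaling and approximation, \eqref{eq:mu} implies that every bounded, compactly supported $v\in W^{1,2}$ with $\int v^2dV=I_v$ satisfies
\[
  (\mu(\omega)+2n-\kappa)I_v\le Q(v)-\int v^2\log v^2\,dV+I_v\log I_v .
\]
Take $v=\chi_ju_a+\xi$. For large $j$ we have $Q(v)=Q(\chi_ju_a)+2Q(u_a,\xi)+Q(\xi)$. The other terms converge as $j\to\infty$, since $u_a^2(1+|\log u_a^2|)\le C_a(u^{2a_0}+u^2)$. This proves \eqref{eq:test} with $u_a$ in place of $u$. Finally let $a\nearrow1$. The convergence is smooth on $\operatorname{supp}\xi$. Elsewhere it is dominated on $\{u\le1\}$ and monotone on $\{u>1\}$.
\end{proof}

\begin{proof}[Proof of the inequality in Theorem~\ref{thm:local}]
We may assume $\mu(\omega)>-\infty$. For $s\in\cH_0$, the component $s_0$ is the constant value of $s/h_0$ on $E$, by Theorem~\ref{thm:SZ} and Lemma~\ref{lem:weights}(i). The functional $\ell_E(s)=s_0$ is nonzero, since $\ell_E(h_0)=1$. Let $h\in\cH_0$ be a unit vector orthogonal to its kernel, and put $u=|h|_\phi$.

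Proposition~\ref{prop:moment} gives $\int\tau u^2dV\le0$. Away from the zeros of $h$ we have $\ddb\log u^2=\Ric(\omega)-\omega$. So by \eqref{eq:holder}, Lemma~\ref{lem:test} applies with $\kappa=n$. Together with Jensen's inequality, Lemma~\ref{lem:vol} and \eqref{eq:CN}, it yields
\begin{equation}\label{eq:chain}
\begin{aligned}
  \mu(\omega)+n&\le-\int u^2\log u^2\,dV\le\int\tau u^2\,dV+\log\int e^{-\tau}dV\\
  &\le\log\W=\mu(\omega_0)+n .
\end{aligned}
\end{equation}
This is the desired inequality.
\end{proof}

\section{The case of equality}\label{sec:equality}

Throughout this section we assume that $\mu(\omega)=\mu(\omega_0)$.

\subsection{Producing the vector field}

\begin{prop}\label{prop:soliton}
The section $h$ has no zeros. The function $f=-\log(\W|h|_\phi^2)$ makes $(N,\omega,\nabla f)$ a shrinker, and it is normalized as in \eqref{eq:norm}. Moreover $\tau=f$ almost everywhere, and $\vol\{f\le\lambda\}=V(\lambda)$ for all $\lambda$.
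\end{prop}

\begin{proof}
All inequalities in \eqref{eq:chain} are equalities. The last one gives $\int e^{-\tau}dV=\W$, so $\vol\{\tau<\lambda\}=V(\lambda)$ for almost every $\lambda$. Equality in Jensen's inequality gives $u^2=e^{-\tau}/\W$ almost everywhere. The last sentence of the proposition follows by right continuity. In particular $f\ge\lambda_0$ and $\int f^2e^{-f}dV<\infty$.

Next, \eqref{eq:test} is an equality at $\xi=0$. Its first variation there is
\[
  -4\Delta u+(S-n)u-u\log u^2=(\log\W)\,u\qquad\text{on }\{u>0\}.
\]
On this set $\Ric(\omega)+\ddb f=\omega$, so the equation becomes
\begin{equation}\label{eq:EL}
  \Delta f-|\partial f|^2+f=0,\qquad\text{equivalently}\qquad|\partial f|^2=f+n-S .
\end{equation}
Suppose $h(x)=0$. As $S$ is bounded near $x$, the function $\sqrt{f-\lambda_0+1}$ has bounded gradient on the complement of a complex hypersurface in a ball around $x$. So it is bounded there, whereas $f\to\infty$ at $x$. Thus $h$ has no zeros.

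It remains to show that $\nabla f$ is holomorphic, that is, that the $(2,0)$-part $A=(f_{ij})$ of its Hessian vanishes. In a unitary frame, the Ricci identity and \eqref{eq:EL} give
\[
  f_{ij\bar j}-f_{ij}f_{\bar j}=(\Delta f)_i+\Ric_{i\bar j}f_j-f_{ij}f_{\bar j}=(f_{i\bar j}+\Ric_{i\bar j})f_j-f_i=0 .
\]
Multiply by $\chi^2f_{\bar i}e^{-f}$, with $\chi\in C_c^\infty$, and integrate by parts. By the Cauchy--Schwarz inequality,
\[
  \int\chi^2|A|^2e^{-f}dV\le4\int|\partial\chi|^2|\partial f|^2e^{-f}dV .
\]
In the same way, multiplying the first form of \eqref{eq:EL} by $\chi^2fe^{-f}$ gives
\[
  \int\chi^2|\partial f|^2e^{-f}dV\le\int(2\chi^2+4|\partial\chi|^2)f^2e^{-f}dV .
\]
Take $\chi=\chi_j$. The second estimate shows $\int|\partial f|^2e^{-f}dV<\infty$, and then the first shows $A=0$.
\end{proof}

If $M$ is compact then $N=M$, and Theorem~\ref{thm:EZ} finishes the proof. So let $M$ be noncompact. Then $V$ is strictly increasing on $[\lambda_0,\infty)$. It is also continuous, because the critical set of $f_0$ is a proper analytic subset.

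\subsection{Comparing the two gradings}
We write $X'=\nabla f$, and $\gamma'_t$, $T'$, $R'_{k,w}$ for the objects of Section~\ref{sec:weights} attached to the shrinker $N$. Using $\sqrt\W\,h$ we identify $L$ with $-K_N$, so that $e^{-\phi}=e^{-f}dV$. From now on we take $h_0=1$. This only multiplies $\ell_E$ by a constant, so Proposition~\ref{prop:soliton} holds with the same $f$. The symbol $\sigma_w$ still denotes a Fourier component on $B$ with respect to $T$, the torus of $M$.

\begin{lem}\label{lem:triangular}
If $\sigma\in R'_{k,a}$, then $\sigma_w=0$ for all $w<a$.
\end{lem}

\begin{proof}
For $r\in\R$ let $\phi^r=(\gamma'_r)^*\phi$. Its curvature is a shrinker on $(N,X')$ with potential $f\circ\gamma'_r$ and entropy $\mu(\omega_0)$. We apply the preceding results to $\phi^r$, \emph{keeping the inclusion $B\subset N$ fixed}. Let $\tau^r$ be the resulting function of Definition~\ref{def:tau}.

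By Lemma~\ref{lem:weights}(ii), $\cH_k(\phi^r)$ is the Hilbert sum of the $R'_{k,a}$. On $R'_{k,a}$, the squared norm for $\phi^r$ is $e^{-ar}$ times that for $\phi$. For $r=0$ the functional $\ell_E$ is represented by a constant function, by our choice of trivialization. Hence it annihilates $R'_{0,a}$ for all $a\ne0$, and so it is represented by a constant for every $r$. Proposition~\ref{prop:soliton} then gives
\[
  \tau^r=f\circ\gamma'_r\quad\text{almost everywhere.}
\]

Now fix $k$ and $w$. Let $\ell(s)$ be a linear function of $s_w$ which does not vanish identically on $R'_k$. Let $c_a$ be the squared norm of $\ell|_{R'_{k,a}}$ with respect to $\phi$. Consider a unit vector of $\cH_k(\phi^r)$ orthogonal to $\ker\ell$. Its component in $R'_{k,a}$ has squared norm $c_ae^{ar}/\sum_bc_be^{br}$. Since $f\circ\gamma'_r$ is $T'$-invariant, distinct components are also orthogonal with this weight. So Proposition~\ref{prop:moment} and Lemma~\ref{lem:weights}(ii) give
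\[
  \sum_a(a-w)\,c_a\,e^{(a-w)r}\le0\qquad\text{for all }r .
\]
The finitely many terms with $a<w$ tend to zero as $r\to\infty$. Therefore $c_a=0$ for every $a>w$. As $\ell$ was arbitrary, this is the claim.
\end{proof}

Define $\iota\colon R'_{k,w}\to R_{k,w}$ by $\iota(\sigma)=\sigma_w$, and extend it linearly to $\bigoplus_kR'_k$. Consider the open embeddings
\[
  \eta_t=\gamma'_t\circ\gamma_{-t}\colon\ \gamma_t(B)\longrightarrow N,
\]
whose domains exhaust $M$. For $\sigma\in R'_{k,w}$, Lemma~\ref{lem:triangular} and \eqref{eq:fourier} show that $\eta_t^*\sigma=e^{wt/2}\gamma_{-t}^*\sigma$ tends to $\sigma_w$ in $L^2(B)$. Using $\eta_t\circ\gamma_r=\gamma'_r\circ\eta_{t-r}$, we conclude that
\begin{equation}\label{eq:limit}
  \eta_t^*\sigma\longrightarrow\iota(\sigma)\qquad\text{locally uniformly on $M$, as }t\to\infty .
\end{equation}
In particular $\iota$ is a ring homomorphism.

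\begin{lem}\label{lem:count}
The map $\iota$ is injective. For each $\lambda\ge\lambda_0$, the codimension of $\iota(R'_{k,\le k\lambda})$ in $R_{k,\le k\lambda}$ is $o(k^n)$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:triangular}, $P_{k,\lambda}$ has the same rank as its restriction
\begin{equation}\label{eq:P}
  P_{k,\lambda}\colon R'_{k,\le k\lambda}\longrightarrow R_{k,\le k\lambda}.
\end{equation}
This rank is at least $V(\lambda)k^n-o(k^n)$, by Lemma~\ref{lem:vol}, Proposition~\ref{prop:soliton} and the continuity of $V$. Both spaces in \eqref{eq:P} have dimension at most $V(\lambda)k^n+o(k^n)$, by Lemma~\ref{lem:weights}(iii) applied to $N$ and to $M$. So both have dimension $V(\lambda)k^n+o(k^n)$, and the kernel of \eqref{eq:P} has dimension $o(k^n)$.

It remains to prove injectivity. We use a counting argument familiar from the comparison of volumes of valuations, cf.\ \cite{LX}. Suppose $0\ne\sigma\in R'_{k_1,w}$ and $\sigma_w=0$. Then all Fourier components of $\sigma$ have weight at least $w+\delta$, for some $\delta>0$. Fix a large $\lambda_1$, and put $k=m(k_1+1)$ and $\lambda=(w+\delta+\lambda_1)/(k_1+1)$. By Lemma~\ref{lem:triangular}, the space
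\[
  \sigma^m\cdot\bigoplus_{m\lambda_1<a\le m(\lambda_1+\delta)}R'_{m,a}
\]
lies in the kernel of \eqref{eq:P}. Its dimension is $(V(\lambda_1+\delta)-V(\lambda_1))m^n+o(m^n)$. This is a contradiction as $m\to\infty$.
\end{proof}

\subsection{Convergence to a biholomorphism}

\begin{prop}\label{prop:eta}
The maps $\eta_t$ converge locally uniformly to a biholomorphism $\eta\colon M\to N$ with $\eta_*X=X'$.
\end{prop}

\begin{proof}
By Theorem~\ref{thm:SZ} we can choose $d\ge1$ such that $-dK_M$ and $-dK_N$ are very ample over the respective affine cones, and such that each $R'_{md}$, $m\geq1$, is spanned by products of $m$ elements of $R'_d$.

\proofstep{Step 1: The sections in $\iota(R'_d)$ have no common zero.}
Suppose that they all vanish at $p\in M$. Then all elements of $\iota(R'_{md})$ vanish to order at least $m$ at $p$. Choose $s^0,\dots,s^n\in R_d$ such that $s^0(p)\ne0$ and the $s^i/s^0$, $i\geq1$, are coordinates centered at $p$. Consider the monomials of degree $m$ in these sections that are divisible by $s^0$. There are $\binom{m+n-1}{n}$ of them, and their $(m-1)$-jets at $p$ are linearly independent. So they are independent modulo $\iota(R'_{md})$. They lie in $R_{md,\le Cm}$ for a fixed $C$, which contradicts Lemma~\ref{lem:count}.

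\proofstep{Step 2: The limit exists and is an open embedding.}
Let $\sigma^0,\dots,\sigma^q$ generate $R'_d$ over $R'_0$. Together with generators $y'_j$ of the algebra $R'_0$, they embed $N$ as a closed submanifold of $\mathbb P^q\times\C^{l'}$. In these coordinates $\eta_t=([\eta_t^*\sigma^i],\eta_t^*y'_j)$. By \eqref{eq:limit} and Step~1, $\eta_t$ converges locally uniformly to the algebraic morphism
\[
  \eta=([\iota(\sigma^i)],\iota(y'_j))\colon M\to N .
\]
Passing to the limit gives $\eta\circ\gamma_r=\gamma'_r\circ\eta$. It also gives $\sigma^i\circ\eta=(\det D\eta)^{d}\,\iota(\sigma^i)$, so $\det D\eta$ has no zeros. A local biholomorphism which is a locally uniform limit of injective holomorphic maps is injective. Thus $\eta$ identifies $M$ with a Zariski open subset of $N$, and $\iota$ becomes restriction of sections.

\proofstep{Step 3: $\eta$ is surjective.}
Let $y$ be one of the components of $\pi$, viewed as a rational function on $N$. Suppose it has a pole along a prime divisor $D$. Choose $\sigma^0,\dots,\sigma^{n-1}\in R'_d$ such that no nonzero homogeneous polynomial in them vanishes on $D$. Consider the products of $y^j$, $1\le j\le m$, with the monomials of degree $m$ in the $\sigma^i$. There are $m\binom{m+n-1}{n-1}$ of these, and they lie in $R_{md,\le Cm}$ for a fixed $C$. Every nontrivial linear combination has a pole along $D$, so they are independent modulo $\iota(R'_{md})$. This again contradicts Lemma~\ref{lem:count}.

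Hence $\pi\colon M\to\C^l$ extends holomorphically to $N$. Since $\pi$ is proper on $M$, the subset $M$ is closed in $N$, and so $M=N$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:local}]
If $\mu(\omega)=\mu(\omega_0)$, then $(\eta^*\omega,X)$ is a shrinker on $M$ by Propositions~\ref{prop:soliton} and~\ref{prop:eta}. Composing $\eta$ with the biholomorphism given by Theorem~\ref{thm:EZ} produces $\psi$. The converse holds because $\mu$ is an isometry invariant.
\end{proof}

\begin{rmk}\label{rmk:sharp}
Restricting $\omega_0$ to a proper open neighborhood of $E$ does not decrease $\mu$, so completeness is needed in Theorem~\ref{thm:local}. To see that $h_0$ is needed, let $M$ be flat $\C^n$, so that $E$ is a point and $\mu(\omega_0)=0$. Take $N=\mathbb P^n$ and $L=\mathcal O(1)$ with the Fubini--Study metric. Constants minimize \eqref{eq:mu} for the K\"ahler--Einstein metric $(n+1)\omega$, and hence also for the smaller metric $\omega$. This gives $\mu(\omega)=n^2-n-\log n!$. So the rigidity statement fails for $n=1$, and the inequality fails for $n\ge2$.
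\end{rmk}

\section{Applications}\label{sec:appl}

To deduce Theorem~\ref{thm:main} we take $N=M$, $L=-K_M$ and $e^{-\phi}=e^{-F}dV$. We may assume $\mu(\omega)>-\infty$. By Theorem~\ref{thm:local} it suffices to find a holomorphic function $h_0$ which is nonzero on $E$ and satisfies $\int|h_0|^2e^{-\phi}<\infty$.

\subsection{Finite weighted volume}
In case (a) we take $h_0=1$. The same choice proves the corollary.

\begin{proof}[Proof of Corollary~\ref{cor:germ}]
Apply Theorem~\ref{thm:local} to $M=M_1$, $N=M_2$, $L=-K_N$ and $h_0=1$. Either $\mu(\omega_2)<\mu(\omega_1)$, or we may identify the two K\"ahler manifolds. In the second case the soliton equations show that $P=X_2-X_1$ is parallel. Then $\Ric(P)=0$, so $[P,X_1]=\nabla_PX_1=P$. Hence the time one flow of $P$ is a holomorphic isometry pulling $X_1$ back to $X_2$. If $E_1$ and $E_2$ have biholomorphic neighborhoods, then the entropy inequality holds in both directions, which excludes the first alternative.
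\end{proof}

\subsection{Bounded curvature}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(b)}]
By case (a) we may assume that $M$ is noncompact. Testing \eqref{eq:mu} with cutoff functions shows that the volumes of unit balls are bounded below, as in \cite{Per}. In particular $M$ has infinite volume. By Shi's smoothing \cite{Shi}, $\omega$ is uniformly equivalent to a K\"ahler metric whose curvature is bounded together with all its derivatives. The injectivity radius of that metric is bounded below \cite{CGT}. So every point is the center of a holomorphic coordinate ball of fixed radius, in which $\omega$ is uniformly equivalent to the Euclidean metric \cite[Prop.~1.2]{TY}.

Fix $\lambda>|\lambda_0|$ and put $\rho=\rho_\lambda/2$. Lemma~\ref{lem:vol} did not use the integrability of $h_0$. It shows that $\{\rho<0\}$ has finite volume, so $\rho\not\equiv-\infty$. Let $Z$ be the closed set of points near which $e^{-\rho}$ is not integrable. Averaging \eqref{eq:Pl} for $\rho_\lambda$ and for $\rho_{\lambda_0}=0$ gives
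\[
  \int_{\gamma_{-t}(B)}e^{-\phi-\rho}\ge e^{(\lambda+\lambda_0)t/2-C_0}\int_Be^{-\phi_0}\longrightarrow\infty .
\]
Therefore $Z$ meets $E$.

We claim that $Z$ is compact. Otherwise take coordinate balls as above, centered at points of $Z$ tending to infinity. For a uniform $C$, the functions $\rho+C|z|^2$ are plurisubharmonic in these balls and bounded above. They equal $C|z|^2$ outside sets whose measure tends to zero. So a subsequence converges to $C|z|^2$ in $L^1_{\rm loc}$. By Skoda's integrability theorem, their Lelong numbers at the origin are bounded below by a positive constant. This contradicts the upper semicontinuity of Lelong numbers.

Choose $\chi\in C_c^\infty(M)$ equal to $1$ near $Z$. Since $\ddb(\phi+\rho)\ge\omega/2$, Theorem~\ref{thm:L2}(i) gives $U$ with $\dbar U=\dbar\chi$ and $\int|U|^2e^{-\phi-\rho}<\infty$. The function $U$ is holomorphic near $Z$ and must vanish on $Z$. So $h_0=\chi-U$ is holomorphic and equals $1$ at a point of $E$, hence on all of $E$. It is square-integrable because $\rho\le0$.
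\end{proof}

\subsection{Complete K\"ahler metrics on $\C^n$}

\begin{proof}[Proof of Theorem~\ref{thm:main} in case \textup{(c)}]
Regard $\phi$ as a function. For $\beta>0$ let $\cA_\beta=\cH_0(\beta\phi)$ be the space of entire functions $h$ for which $|h|^2e^{-\beta\phi}$ is Lebesgue integrable. Every point of $\C^n$ is the exceptional fiber of the flat shrinker centered there. So it suffices to prove $\cA_1\ne0$. We show that
\[
  \mathcal I=\{\beta>0\mid\cA_\beta\ne0\}
\]
is open and closed in $(0,\infty)$. It contains all large integers by Theorem~\ref{thm:L2}(ii).

\proofstep{Step 1: Openness.}
Let $0\ne h\in\cA_\beta$, and measure forms using $\omega$. For $\chi=\chi_j$ with $j$ large we have $\beta^{-1}\|h\dbar\chi\|^2_{\beta\phi}<\|\chi h\|^2_{\beta\phi}$. As $\chi$ has compact support, this persists when $\beta$ is replaced by a nearby $\beta'$. Theorem~\ref{thm:L2}(i) gives $U$ with $\dbar U=h\dbar\chi$ and $\|U\|_{\beta'\phi}<\|\chi h\|_{\beta'\phi}$. Then $0\ne\chi h-U\in\cA_{\beta'}$.

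\proofstep{Step 2: Closedness.}
Let $\beta_j\in\mathcal I$ converge to $\beta>0$. Choose a point at which none of the countably many spaces $\cA_{\beta_j}$ vanishes identically. Take it as the origin and as the center of the flat shrinker. Then $\lambda_0=-n$, and \eqref{eq:Pl} reads
\[
  (\phi+\rho)(e^{-t/2}z)\le\phi_0(z)+C_0-(\lambda+n)t\qquad(z\in B,\ t\ge0).
\]
For $\omega$-plurisubharmonic $\rho\le0$, this is equivalent to $\rho\le(\lambda+n)\log|z|^2+O(1)$ near $0$. One direction is immediate. For the other, apply the maximum principle to $(\phi+\rho)(\zeta z)-(\lambda+n)\log|\zeta|^2$ on the unit disc. Consequently the function $\tau_j$ attached to $\beta_j\phi$ satisfies $\tau_j+n=\beta_j(\tau+n)$.

Let $h_j\in\cA_{\beta_j}$ be a unit vector orthogonal to the functions vanishing at $0$. Write the measure $|h_j|^2e^{-\beta_j\phi}$ as $u_j^2\,dV$, where $dV$ is the volume form of $\omega$. Proposition~\ref{prop:moment} gives
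\begin{equation}\label{eq:tight}
  \int(\tau+n)\,u_j^2\,dV\le n/\beta_j .
\end{equation}
By \eqref{eq:holder}, $\int u_j^{2a_0}dV$ is bounded for some $a_0<1$. By Lemma~\ref{lem:test} with $\kappa=n\beta_j$, the integrals $\int u_j^2\log u_j^2\,dV$ are bounded above. Hence $\int u_j^2\log^+u_j^2\,dV$ is bounded, and the measures $u_j^2dV$ give uniformly small mass to sets of small volume. By \eqref{eq:tight} they also give uniformly small mass to $\{\tau\ge\lambda\}$ for large $\lambda$, and $\{\tau<\lambda\}$ has finite volume. So some compact set has mass at least $1/2$ for every $j$.

By Montel's theorem, a subsequence of the $h_j$ converges locally uniformly. The limit is nonzero by what we have just shown, and it lies in $\cA_\beta$ by Fatou's lemma.
\end{proof}

\appendix
\section{Berndtsson's convexity on complete K\"ahler manifolds}

The following is Berndtsson's theorem \cite{Ber}. Since $N$ need not be pseudoconvex and our weights are not smooth, we include a proof. It uses the tensor power method of Deng--Wang--Zhang--Zhou \cite{DWZZ}.

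\begin{prop}\label{prop:convex}
Let $\omega=\ddb\phi$ be a complete K\"ahler metric on $N$. Let $v_t$, $t\in\R$, be functions on $N$ with $v_0=0$ and $|v_t-v_{t'}|\le A|t-t'|$, such that $\phi+v_{\operatorname{Re}\zeta}$ is plurisubharmonic on $N\times\C$. Give $\cH_k$ the norms $\|s\|_t^2=\int|s|^2e^{-(k+1)(\phi+v_t)}$. Then $\log\|\ell\|_t^2$ is convex in $t$ for every bounded linear functional $\ell\ne0$.
\end{prop}

\begin{proof}
Replacing $L$ by $(k+1)L$, we may assume $k=0$. Replacing $v$ by $(1-c)v$ and letting $c\searrow0$ at the end, we may assume $\ddb(\phi+v)\ge c\,\omega$ on $N\times\C$ with $0<c<1$. Adding a linear function of $t$ to $v_t$ adds the same function to $\log\|\ell\|_t^2$. So it is enough to prove that
\[
  \|\ell\|_{t_0}\le\max(\|\ell\|_{t_1},\|\ell\|_{t_2})\qquad\text{for }t_1<t_0<t_2 .
\]

Let $\Sigma=\C/2\pi i\mathbb Z$, with coordinate $\zeta$ and $t=\operatorname{Re}\zeta$. The product metric on $N^m\times\Sigma$ is complete. The curvature of
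\[
  \Psi=\sum_{i=1}^m(\phi+v_t)(x_i)+2t^2+\log|e^\zeta-e^{t_0}|^2
\]
is at least $c$ times that metric. Fix $s\in\cH_0$ with $\|s\|_{t_0}=1$, and fix $\eps\in(0,1)$. Let $\chi(\zeta)$ be a cutoff function equal to $1$ near $t_0$ and supported in the $\eps$-disc around $t_0$. Below, $C_\eps$ denotes constants independent of $m$.

The form $\dbar\chi\wedge d\zeta\wedge s^{\otimes m}$ has squared $\Psi$-norm at most $C_\eps e^{mA\eps}$. By Theorem~\ref{thm:L2}(i) it equals $\dbar U$, where $U$ obeys a bound of the same form. The pole of $\Psi$ forces $U$ to vanish on $\{\zeta=t_0\}$. Thus
\[
  \chi\,d\zeta\wedge s^{\otimes m}-U=d\zeta\wedge H_\zeta
\]
is holomorphic and $H_{t_0}=s^{\otimes m}$. The integral of $\|H_\zeta\|_t^2$ over $\{t_1-1<t<t_2+1\}$ is at most $C_\eps e^{mA\eps}$.

The space of square-integrable holomorphic sections on $N^m$ is the Hilbert tensor power $\cH_0^{\otimes m}$. By the sub-mean value inequality on $\eps$-discs, $\zeta\mapsto H_\zeta$ is a holomorphic map into this space, and $\|H_\zeta\|_t^2\le C_\eps e^{2mA\eps}$ for $t_1\le t\le t_2$. The functional $\ell^{\otimes m}$ has norm $\|\ell\|_t^m$. The maximum principle for $\ell^{\otimes m}(H_\zeta)$ on the compact annulus $\{t_1\le t\le t_2\}$ therefore gives
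\[
  |\ell(s)|^{2m}\le C_\eps e^{2mA\eps}\max(\|\ell\|_{t_1},\|\ell\|_{t_2})^{2m}.
\]
Take $m$-th roots, let $m\to\infty$, and then let $\eps\to0$.
\end{proof}

\end{document}
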